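\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fa}{\mathfrak{a}}

\title{Little cubes, Lipschitz maps, and the homology of function spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much of the rational homology of an iterated loop space $\Omega^nY$ is carried by $L$-Lipschitz maps, for every simply connected finite complex $Y$. If $Y$ is rationally hyperbolic, the logarithm of the rank has order exactly $L^n/(\log L)^{n-1}$. The question goes back to Gromov, who settled the case $n=1$. The upper bound holds for maps out of any finite $n$-dimensional complex, and for equivariant maps under a finite group. It follows from a vanishing theorem for cup products, which we prove by sweeping out the domain by loops that almost entirely overlap.
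\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The little $n$-cubes operad acts on $n$-fold loop spaces, and the approximation theorem \cite{May} identifies $\Omega^n\Sigma^nX$, for connected $X$, with a space of labelled particles. Nonabelian Poincar\'e duality gives a similar description of maps out of a manifold. May, Zhang, and Zou \cite{MZZ} express that duality, in the presence of a finite group $G$, through $\Lambda$-sequences and bar constructions. The use they hope for is the calculation of invariants of function $G$-spaces.

The particles in these models can be arbitrarily small. When source and target have metrics, however, an $L$-Lipschitz map has room for only about $L^n$ of them, and one can ask how much homology fits into that room. In the language of Morse theory, this question was raised by Gromov in 1978 \cite[\S1.1]{Gr1}. He asked for the asymptotic homology of the sublevel sets of the Lipschitz constant on a function space, expressed through the usual invariants of the source and target. The homology of a sublevel set itself is sensitive to the metrics. We study the part that survives in the whole function space.

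\begin{defn}
Let $G$ be a finite group, $(K,K_0)$ a pair of finite simplicial $G$-complexes, and $Y$ a based finite simplicial $G$-complex. We allow $K_0$ to be empty. Let $F$ be the space of $G$-maps $K\to Y$ that send $K_0$ to the basepoint, and let $F_L$ be its subspace of $L$-Lipschitz maps. A homology class is \emph{carried by} $L$-Lipschitz maps if it comes from $F_L$. Define
\[ \beta(L)=\dim \operatorname{im}\big(H_*(F_L;\bQ)\to H_*(F;\bQ)\big), \]
summed over all degrees. We write $\beta_n(Y;L)$ for the same invariant of the component $\Omega^n_0Y$ of the constant map in the space of maps $(I^n,\partial I^n)\to (Y,*)$.
\end{defn}

Metrics are linear on simplices. Changing them, or replacing a triangulated manifold by a Riemannian one, changes $L$ by a bounded factor and affects none of our statements. We write $a\asymp b$ when $a/b$ lies between two positive constants for all large $L$.

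If $K$ has dimension $n$, sampling maps on a grid gives $\log\beta(L)\leq CL^n$. Recall that a simply connected finite complex is \emph{elliptic} if $\pi_*(Y)\otimes\bQ$ is finite dimensional, and \emph{hyperbolic} otherwise. Gromov proved that $H_k(\Omega Y)$ is carried by $Ck$-Lipschitz loops. Thus for $n=1$ and hyperbolic $Y$ the sampling bound has the right order. For $n\geq 2$ it never does.

\begin{thm}\label{main}
Let $Y$ be a simply connected finite complex and let $n\geq 2$.
\begin{enumerate}[(i)]
\item If $Y$ is hyperbolic, then
\[ \log\beta_n(Y;L)\asymp \frac{L^n}{(\log L)^{n-1}}. \]
\item If $Y$ is elliptic, then $\beta_n(Y;L)\asymp L^{nr}$, where $r=\sum_{j\geq 1}\dim\pi_{n+2j}(Y)\otimes\bQ$.
\end{enumerate}
\end{thm}

Part (ii) is elementary and is included for completeness. The upper bound in (i) is a case of the following general result. It applies to all fixed point spaces of a function $G$-space, and it does not need the connectivity hypothesis of nonabelian Poincar\'e duality.

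\begin{thm}\label{upper}
Suppose that $K$ has dimension $n\geq 2$ and that $Y^H$ is simply connected for every subgroup $H\subset G$. Then there is a constant $C$ such that
\[ \log\beta(L)\leq C\,\frac{L^n}{(\log L)^{n-1}} \quad\text{for all } L\geq 2. \]
\end{thm}

Both theorems rest on a vanishing property of cup products. For $n\geq 2$, the algebra $H^*(\Omega^n_0Y;\bQ)$ is free graded commutative on its primitive elements.

\begin{thm}\label{vanish}
Let $Y$ be a simply connected finite complex and let $n\geq 2$. There is a constant $C$ such that, for all $m\geq 1$ and $L\geq 2$, a product of $m$ primitive classes in $H^*(\Omega^n_0Y;\bQ)$ restricts to zero on the $L$-Lipschitz maps if its degree exceeds $CL\,m^{1-1/n}$.
\end{thm}

This explains the logarithm. A product of $m$ generators of degree $k$ can survive only if $m(k/L)^n$ is bounded. Thus a generator of degree $k$ behaves as though it needed a little cube of side $k/L$ to itself. Since the Pontryagin product is commutative, filling many little cubes from a small stock of generators produces few classes. One needs more generators than cubes, and that forces $k$ to be about $\log L$. There are then about $(L/\log L)^n$ cubes, and each contributes about $\log L$ to the logarithm of the rank.

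\begin{rem}
The closest earlier work after Gromov's is that of Block, Manin, and Weinberger \cite{BMW}, who study the persistent homology of the Lipschitz filtration. In their terms, $\beta(L)$ counts the infinite bars born by level $L$. For simply connected targets and domains other than the circle, their theorems treat one homological degree at a time, and they point out that the dependence on the degree is not understood. The sum over all degrees is exactly what matters here. Degree zero has a large literature; see \cite{Man}. A logarithmic loss of a different kind, in the largest degree of an $L$-Lipschitz self-map of a manifold, was found by Berdnikov, Guth, and Manin \cite{BGM}. The parallel question for configurations of discs of a fixed radius was raised by Guth and Alpert \cite{Alp}.
\end{rem}

In Section \ref{prel}, we set up finite dimensional approximations and recall what we need from the work of Gromov and Chen. In Section \ref{sweep}, we represent generators by integrals over a family of loops in the domain, chosen so that the union of any $m$ loops is short, and we prove Theorem \ref{vanish}. The family adapts the ``bend and cancel'' construction that Guth \cite{Guth} introduced for families of cycles. Integrating over finite sets of points in the domain is the cochain side of factorization homology; compare \cite{GTZ}. In Section \ref{model}, we show that these integrals give a model for a general function space relative to a skeleton. We prove Theorem \ref{upper} in Section \ref{count}. The lower bound comes from the little cubes operad and the theory of F\'elix, Halperin, and Thomas, and it is proven in Section \ref{lower}. In Section \ref{remarks}, we observe that Theorem \ref{vanish} is sharp and say what we have left open.

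\section{Finite dimensional and de Rham preliminaries}\label{prel}

From now on $n\geq 2$. The letters $c$ and $C$ denote positive constants that depend only on $G$, $K$, and $Y$; unless numbered, they may change from line to line. Ranks are the same over $\bQ$ and $\bR$, and we use real coefficients through Section \ref{count}. We write $\sA$ for differential forms and $\Lambda V$ for the free graded commutative algebra on $V$.

We use two theorems of Gromov \cite{Gr1}, \cite[Chapter 7]{Gr2}.

\begin{thm}[Gromov]\label{gromov}
Let $Y$ be a simply connected finite complex.
\begin{enumerate}[(i)]
\item For $k\geq 1$, every class in $H_k(\Omega Y)$ is carried by $Ck$-Lipschitz loops.
\item The number of elements of $\pi_n(Y)$ that have an $L$-Lipschitz representative is bounded by a polynomial in $L$.
\end{enumerate}
\end{thm}

These are often stated for closed manifolds, and (i) in terms of length. That is no restriction: $Y$ is a Lipschitz retract of a simply connected closed manifold, namely the double of a thickening, and families of broken geodesics can be parametrized proportionally to length.

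Now assume the hypotheses of Theorem \ref{upper}. Embed $Y$ equivariantly, and linearly on simplices, in an orthogonal representation $\bR^D$, with the basepoint at $0$. Let $U$ be an invariant open regular neighborhood of $Y$, so that there is a Lipschitz retraction $U\to Y$ that is a $G$-homotopy equivalence. Choose $0<\delta\leq 1$ so that $U$ contains all points within $2\delta$ of $Y$.

Subdivide $K$ barycentrically, and then divide each simplex into cubes, one for each vertex. This makes $K$ a complex of unit cubes in which the stabilizer $G_Q$ of a cube $Q$ fixes $Q$ pointwise. Let $K'$ be the union of $K_0$ and the $(n-1)$-skeleton. When considering $\Omega^nY$, we simply take $K=I^n$ and $K'=K_0=\partial I^n$.

\begin{con}\label{grid}
Fix $L\geq 2$ and an integer $q$ with $1\leq q\leq L$. Let $R$ be the least multiple of $q$ such that $R\geq \sqrt n\,L/\delta$. Then $R\leq CL$. Divide the cubes of $K$ by a grid of mesh $1/R$.

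Fix a smooth even function $\psi\geq 0$, supported in $[-1,1]$, whose integer translates sum to $1$. For a grid vertex $u$, let $\phi_u(x)=\prod_i\psi(R(x_i-u_i))$ on the cubes of $K$ that contain $u$, and let $\phi_u=0$ elsewhere. The $\phi_u$ form a partition of unity, and $\phi_u(x)\neq 0$ only if $u$ is a vertex of the smallest grid cell containing $x$.

Consider equivariant families $b=(b_u)$ of points of $\bR^D$, with $b_u=0$ for $u\in K_0$, and put $f_b=\sum_u\phi_ub_u$. Let $B$ be the set of those $b$ for which $f_b(K)\subset U$. Define $B'$ in the same way using $K'$. These are open subsets of vector spaces, and
\[ \dim B\leq CL^n,\qquad N:=\dim B'\leq CL^{n-1}. \]
For $\Omega^nY$ we have $N=0$.
\end{con}

If $f\in F_L$ and $b_u=f(u)$, then $f_b$ is within $\delta$ of $f$ and is $CL$-Lipschitz. Sampling therefore defines a map $F_L\to B$. By the straight line homotopy, the inclusion of $F_L$ in the space of maps to $U$ factors through $B$ up to homotopy. That space of maps is equivalent to $F$.

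We next recall some forms on loop spaces. Let $X$ be one of the simply connected manifolds $U^H$. An \emph{iterated integral} is an expression
\[ e_0^*\omega_0\wedge\int_{0\leq t_1\leq\cdots\leq t_r\leq 1} e_{t_1}^*\omega_1\wedge\cdots\wedge e_{t_r}^*\omega_r, \]
where $\omega_i\in\sA(X)$ and $e_t$ evaluates a loop at time $t$. It defines a form on the parameter space of any smooth family of loops, and the loops may have breaks at finitely many fixed times \cite{Chen}.

Let $\Lambda V\to\sA(X)$ be a minimal model and fix a homogeneous basis $\{v\}$ of $V$. Then $V^k$ is dual to $\pi_k(X)\otimes\bR$. This embeds in $H_{k-1}(\Omega X)$, which is computed by a finitely generated tensor algebra, so that
\begin{equation}\label{exp}
\dim V^k\leq e^{Ck}.
\end{equation}
The following statement combines results of Chen \cite{Chen} and of Vigu\'e-Poirrier and Sullivan \cite{VS}.

\begin{prop}\label{chen}
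There are finite sums $\bar v$ of iterated integrals, of degree $|v|-1$, with the following properties.
\begin{enumerate}[(i)]
\item $d\bar v=\sum_{|w|<|v|}e_0^*(a_{vw})\,\bar w$ for certain forms $a_{vw}$ of positive degree on $X$. This formula gives $d^2=0$ when the $\bar v$ are treated as free variables.
\item On loops based at any point, the $\bar v$ are closed, and their classes restrict to a basis of the dual of $\pi_*(\Omega X)\otimes\bR$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s$ be the derivation of $\Lambda V\otimes\Lambda\bar V$ given by $sv=\bar v$ and $s\bar v=0$, and set $d\bar v=-s(dv)$. By minimality, this differential has the form in (i). The Hochschild--Kostant--Rosenberg map, from the normalized Hochschild complex of $\Lambda V$ with its shuffle product to $\Lambda V\otimes\Lambda\bar V$, is a surjective quasi-isomorphism of algebras under $\Lambda V$. Its target is a relative Sullivan algebra, so it has a section under $\Lambda V$. Compose the section with Chen's multiplicative map from the Hochschild complex to iterated integrals. This defines the forms $\bar v$ and gives (i).

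Tensoring the section over $\Lambda V$ with $\bR$ gives a quasi-isomorphism from $(\Lambda\bar V,0)$ to the bar construction, which computes $H^*(\Omega X)$ by Chen's theorem. Free generators of the cohomology of a connected $H$-space are dual to its real homotopy groups, and (ii) follows.
\end{proof}

\section{The sweepout and the vanishing of products}\label{sweep}

Vertical segments sweep out the cube, and $m$ of them can have total length $m$. We replace them by paths that spend almost all of their time on a fixed set of segments.

Choose a smooth nondecreasing function $\lambda$ that is $0$ on $(-\infty,0]$ and $1/q$ on $[1/q,\infty)$. For $x,t\in I$ and $s\in I^{n-1}$, define
\[ \chi(x,t)=\sum_{j=0}^{q-1}\lambda(2qx-2j-t),\qquad
\gamma_s(t)=\big(\chi(s_1,t),\dots,\chi(s_{n-1},t),\,t\big). \]
Let $\Gamma\subset I^n$ be the union of the $(q+1)^{n-1}$ vertical segments whose first $n-1$ coordinates lie in $\frac1q\bZ$.

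\begin{lem}\label{paths}
The map $(s,t)\mapsto\gamma_s(t)$ carries each face of $I^n$ to itself. Each path $\gamma_s$ lies in $\Gamma$, except for at most $n-1$ arcs, each of length at most $n/q$.
\end{lem}

\begin{proof}
The first statement holds since $\chi(0,t)=0$ and $\chi(1,t)=1$. Fix $x$. As $t$ varies, the arguments $2qx-2j-t$ range over intervals of length $1$ that are separated by gaps of length $1$. At most one of these intervals meets $(0,1/q)$, and the terms belonging to the others are constantly $0$ or $1/q$. Thus $\chi(x,-)$ is monotone, varies by at most $1/q$, and takes values in $\frac1q\bZ$ outside an interval of times of length at most $1/q$. Apply this to each $s_i$.
\end{proof}

Close $\gamma_s$ up to a loop $\ell_s$ based at the corner $0$: go straight from $0$ to $\gamma_s(0)$, follow $\gamma_s$, go straight to $(0,\dots,0,1)$, and return straight to $0$. The added segments lie in $\partial I^n$, and so does all of $\ell_s$ when $s\in\partial I^{n-1}$. The map $(s,t)\mapsto\ell_s(t)$ is a degree one self-map of $(I^n,\partial I^n)$.

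\begin{defn}\label{forms}
Choose a representative $Q\cong I^n$ of each orbit of $n$-cubes of $K$ not in $K_0$. An equivariant map $f\colon K\to U$ sends $Q$ to $X=U^{G_Q}$. For a basis element $v$ of the minimal model of this $X$, define
\[ y_{Q,v}=\int_{s\in I^{n-1}}\bar v(f\circ\ell_s). \]
That is, given a family of maps $f$ that is smooth on each cube, we pull $\bar v$ back to the product of the parameter space with $I^{n-1}$ and integrate over $I^{n-1}$. The result is a form of degree $|v|-n$, understood to be zero if $|v|<n$. We omit $Q$ from the notation when possible.
\end{defn}

\begin{prop}\label{key}
There is a constant $C_1$, independent of $L$, $q$, and $m$, such that a product of $m$ of the forms $y_{Q,v}$ is identically zero on $B$ if its degree exceeds
\[ C_1Lq^{n-1}+C_1mL/q+N. \]
\end{prop}

\begin{proof}
By Fubini's theorem, the product is a finite sum of integrals over parameters $p$, consisting of $m$ values of $s$ and finitely many times. Each integrand is a product of forms pulled back along maps
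\[ (b,p)\longmapsto f_b(x(p))=\sum_u\phi_u(x(p))\,b_u, \]
where $x(p)$ is a point on one of the $m$ loops. The differential of such a map is $\sum_u\phi_u(x(p))\,db_u$ plus terms that involve only $dp$. Therefore, at a fixed value of $p$, the form on $B$ that is being integrated lies in the exterior algebra generated by the coordinates of those $db_u$ for which $\phi_u$ is nonzero somewhere on the $m$ loops.

We count these coordinates. Points of $K'$ involve only vertices in $K'$, which account for $N$ coordinates. Since $q$ divides $R$, the set $\Gamma$ is a union of grid edges, so its points involve only vertices in $\Gamma$. There are $(q+1)^{n-1}(R+1)$ of these in each $Q$. By Lemma \ref{paths}, what remains of the loops consists of at most $m(n-1)$ arcs of length at most $n/q$, and each of these involves at most $CR/q$ vertices. Since $R\leq CL$, the total is at most the stated number. The exterior algebra vanishes above that degree.
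\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Here $N=0$. The self-map $(s,t)\mapsto\ell_s(t)$ of $(I^n,\partial I^n)$ is homotopic to the identity. Therefore, for every $q$, the form $y_v$ represents the $(n-1)$-fold cohomology suspension of $[\bar v]\in H^*(\Omega Y)$. Suspensions are primitive. By Proposition \ref{chen}(ii), those of positive degree form a basis for the indecomposables of $H^*(\Omega^n_0Y)$. Since this Hopf algebra is commutative and cocommutative, they form a basis for its primitives. It thus suffices to consider products of the $y_v$.

If $\lceil m^{1/n}\rceil\leq L$, apply Proposition \ref{key} with $q=\lceil m^{1/n}\rceil$. Otherwise take $q=1$ and observe that $\dim B\leq CL^n\leq CL\,m^{1-1/n}$.
\end{proof}

\section{A model for the function space relative to a skeleton}\label{model}

The cohomology of a general function space is not free. We show here that it can still be computed from the forms $y_{Q,v}$ together with forms that depend only on the restriction to $K'$.

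Let $E$ be the space of $G$-maps $K\to U$ that are smooth on each cube and whose restriction to $K'$ is $f_{b'}$ for some $b'\in B'$. Give it the $C^\infty$ topology. It contains $B$ and projects to $B'$. If we allow all continuous extensions of the $f_{b'}$, the projection becomes a fibration. By smooth approximation, this does not change the weak homotopy type of the preimage of a point or of an open set. Thus the components of the fibers form a covering space $\widetilde B\to B'$, possibly with some empty fibers, and we obtain a map $E\to\widetilde B$ with connected fibers. It has smooth local sections, since $U$ is open. We write $E_O$ for the preimage of an open set $O\subset\widetilde B$.

By a form on $E$ we mean a compatible family of smooth forms on its smooth singular simplices. These forms compute real cohomology, and the $y_{Q,v}$ are examples. Stokes' theorem and Proposition \ref{chen}(i) give
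\begin{equation}\label{diff}
dy_v=\sum_{|w|<|v|}a_{vw}\,y_w+\theta_v,\qquad
\theta_v=\pm\int_{s\in\partial I^{n-1}}\bar v(f\circ\ell_s),
\end{equation}
where $a_{vw}$ is pulled back by evaluation at the corner $0$ of $Q$. Both $a_{vw}$ and $\theta_v$ depend only on $f|_{\partial Q}$, so they are pulled back from $B'$.

\begin{lem}\label{fiber}
On each fiber of $E\to\widetilde B$, the $y_{Q,v}$ of positive degree are closed and freely generate the cohomology.
\end{lem}

\begin{proof}
They are closed by \eqref{diff}, since forms of positive degree from $B'$ vanish on fibers. The fiber is a product, over the chosen cubes $Q$, of components $Z$ of the spaces of extensions of a fixed map $\partial Q\to X=U^{G_Q}$. Each $Z$ is weakly equivalent to $\Omega^n_0X$. It therefore suffices to show that the $y_v$ give a basis of the dual of $\pi_j(Z)\otimes\bR$ for $j\geq 1$.

A map $g\colon S^j\to Z$ gives a map $S^j\times Q\to X$. Extend it over $D^{j+1}\times\partial Q$ by the fixed boundary values. The resulting map $S^{j+n}\to X$ is the image of $g$ under the isomorphism $\pi_j(Z)\cong\pi_{j+n}(X)$. Restricting to the $\ell_s$ gives a family of based loops parametrized by
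\[ (S^j\times I^{n-1})\cup(D^{j+1}\times\partial I^{n-1})=S^{j+n-1}. \]
Since the sweepout has degree one, this family is adjoint to the same class, up to sign. Let $|v|=j+n$. The integral of $\bar v$ over the second piece is zero, since the loops there do not depend on the coordinate in $D^{j+1}$. Its integral over the first piece is $\langle y_v,g\rangle$. Now apply Proposition \ref{chen}(ii).
\end{proof}

If $y_v$ has degree zero, then $dy_v=\theta_v$. Thus $y_v$ is constant on the fibers of $E\to\widetilde B$, and we regard it as a smooth function on $\widetilde B$. Let $W$ be the graded vector space with basis the symbols $y_{Q,v}$ of positive degree.

\begin{prop}\label{relative}
For open $O\subset\widetilde B$, formula \eqref{diff} defines a differential on
\[ \sM(O)=\sA(O)\otimes\Lambda W, \]
and the evident map $\sM(O)\to\sA(E_O)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
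By Proposition \ref{chen}(i), the coefficient in $d^2y_v$ of each generator $y_w$ of $W$ is zero. Hence $d^2y_v$ lies in $\sA(O)$. It maps to zero in $\sA(E_O)$, and $\sA(O)\to\sA(E_O)$ is injective because there are local sections. Thus $d^2=0$.

Let $O$ be small and convex. Filtering by degree in $\Lambda W$ shows that restriction to a point is a quasi-isomorphism $\sM(O)\to(\Lambda W,0)$. The inclusion of a fiber in $E_O$ is a weak equivalence, so the result follows in this case from Lemma \ref{fiber}. Both sides have Mayer--Vietoris sequences and, since $W$ has finite type, both take disjoint unions to products. The general case follows as in the usual proof of de Rham's theorem.
\end{proof}

\section{The proof of Theorem \ref{upper}}\label{count}

We first bound the contribution of the skeleton.

\begin{lem}\label{base}
The image of $F_L$ in $\widetilde B$ lies in an open set $O$ such that
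\[ \log\dim H^*(O)\leq CL^{n-1}. \]
\end{lem}

\begin{proof}
Choose coordinates on the vector space containing $B'$ by choosing, for one vertex $u$ in each orbit, orthonormal coordinates for $b_u$. Tile this space by closed coordinate cubes of side $\delta/\sqrt D$. Each coordinate is bounded on the image of $F_L$, independently of $L$, so that image meets at most $e^{CN}$ tiles. These tiles lie in $B'$ by the choice of $\delta$.

Fix such a tile, and fix a sampled map $f_{b_0}$ lying over it. Let $f_b$ be another. For each $Q$, the maps $f_{b_0}$ and $f_b$ and the straight line homotopy between them on $\partial Q$ define a $CL$-Lipschitz map $\partial(Q\times I)\to U^{G_Q}$. The homotopy classes of these maps determine which lift of the tile to $\widetilde B$ contains the image of $f_b$. Retracting to $Y^{G_Q}$ and applying Theorem \ref{gromov}(ii), we see that the number of lifts that occur is bounded by a polynomial in $L$.

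A tile has $3^N$ faces. The union of all lifts that meet the image of $F_L$ is therefore a complex with at most $e^{CL^{n-1}}$ cells. Let $O$ be an open regular neighborhood of it.
\end{proof}

Fix this $O$ and let $B_O=B\cap E_O$. Up to homotopy, $F_L\to F$ factors through $B_O\to E_O$. By Proposition \ref{relative},
\begin{equation}\label{rank}
\beta(L)\leq\operatorname{rank}\big(H^*(\sM(O))\to H^*(B_O)\big).
\end{equation}

Put $T=C_1L/q$ and $P=C_1Lq^{n-1}+N$. Define the \emph{mass} of a monomial $y_1\cdots y_m$ in the generators of $W$ to be
\[ \sum_i\max(|y_i|-T,\,0). \]
A monomial of mass greater than $P$ is zero on $B$. Indeed, if $m'$ of its factors have degree greater than $T$, then their product has degree greater than $P+m'T$, and Proposition \ref{key} applies to that product.

\begin{lem}\label{perturb}
The rank in \eqref{rank} is at most $\nu\dim H^*(O)$, where $\nu$ is the number of monomials of degree at most $\dim B$ and mass at most $P+N$.
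\end{lem}

\begin{proof}
Write the differential of $\sM(O)$ as $d_0+d_1$, where $d_0$ is the differential of $\sA(O)$. By \eqref{diff}, each term of $d_1$ replaces one factor of a monomial by a factor of lower degree, or deletes it, and multiplies by a form on $O$. If this lowers the degree of the monomial by $e$, then it lowers the mass by at most $e$.

Choose a linear contraction of $\sA(O)$ onto $H^*(O)$, with inclusion $i$ and homotopy $h$. Since $d_1$ strictly lowers degrees in $\Lambda W$, the homological perturbation lemma applies. With a suitable sign for $h$, it shows that every cohomology class of $\sM(O)$ has a representative in the image of
\[ i_\infty=\sum_{j\geq 0}(hd_1)^ji\colon H^*(O)\otimes\Lambda W\to\sM(O). \]
The operator $hd_1$ preserves total degree, and forms on $O$ have degree at most $N$. Hence, for a monomial $\mu$ and $\alpha\in H^*(O)$, the monomials that occur in $i_\infty(\alpha\otimes\mu)$ are obtained from $\mu$ by lowering degree by at most $N$ in all. Their masses are at least the mass of $\mu$ minus $N$.

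It follows that $i_\infty(\alpha\otimes\mu)$ restricts to the zero form on $B_O$ if $\mu$ has mass greater than $P+N$. The same is true if $\mu$ has degree greater than $\dim B$. The image of $i_\infty$ in $\sA(B_O)$ therefore has dimension at most $\nu\dim H^*(O)$.
\end{proof}

It remains to estimate $\nu$. Write a monomial as the product of its factors of degree greater than $2T$ and its factors of degree at most $2T$.

The first product has degree at most twice its mass, hence at most $2(P+N)$. By \eqref{exp}, there are at most $e^{Cx}$ monomials of degree at most $x$; this is true even for words in the generators. So there are at most $e^{C(P+N)}$ possibilities for the first product.

Again by \eqref{exp}, there are at most $e^{C_2T}$ generators of degree at most $2T$, for some constant $C_2$. Each occurs with exponent at most $\dim B\leq CL^n$. Combining these estimates with Lemmas \ref{base} and \ref{perturb}, we obtain
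\[ \log\beta(L)\leq C\Big(L^{n-1}+Lq^{n-1}+e^{C_1C_2L/q}\log L\Big) \]
for every integer $q$ with $1\leq q\leq L$. For large $L$ we may take
\[ q=\big\lceil 2C_1C_2\,L/\log L\big\rceil. \]
The last term is then at most $L^{1/2}\log L$, and the middle term, which has order $L^n/(\log L)^{n-1}$, dominates. Since $\beta$ is nondecreasing, enlarging $C$ covers the remaining values of $L$. This proves Theorem \ref{upper}. \qed

\section{Little cubes and the proof of Theorem \ref{main}}\label{lower}

We now use rational coefficients. Let $\fg=\pi_*(\Omega Y)\otimes\bQ$, regarded as the Lie algebra of primitive elements of $H_*(\Omega Y)$. We need three facts from \cite[\S\S28, 33, 35]{FHT}. First, if $Y$ is hyperbolic, then $\dim\fg_{\leq k}\geq e^{ck}$ for all large $k$. Second, the connected covers of $Y$ have finite rational category. Third, the homotopy Lie algebra $\fh$ of a simply connected space of finite type and finite rational category has finite depth: $\operatorname{Ext}^j_{U\fh}(\bQ,U\fh)\neq 0$ for some $j$. In this section $U$ denotes the enveloping algebra.

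The next lemma is a variant of a theorem of F\'elix, Halperin, and Thomas \cite{FHT2}. We include a proof because we need the elements $z_i$ to have degree at least $n$.

\begin{lem}\label{brackets}
If $Y$ is hyperbolic, there are homogeneous elements $z_1,\dots,z_l$ of $\fg_{\geq n}$ such that, for all large $k$, the brackets $[x,z_i]$ with $x\in\fg_{\leq k}$ span a space of dimension at least $e^{ck}$.
\end{lem}

\begin{proof}
Let $\fh=\fg_{\geq n}$, which is the homotopy Lie algebra of the $n$-connected cover of $Y$. It suffices to find finitely many $z_i\in\fh$ whose centralizer in $\fh$ is finite dimensional. For then $x\mapsto([x,z_i])_i$ has finite dimensional kernel, while $\dim\fh_{\leq k}$ grows exponentially.

Let $M$ be the graded dual of $U\fh$. Finite depth means that $H_j(\fh;M)\neq 0$ for some $j$. A cycle involves only finitely many elements of $\fh$, so there is a finitely generated graded subalgebra $\fe$ such that $H_j(\fe;M)\to H_j(\fh;M)$ is nonzero.

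Suppose that every finite set has infinite dimensional centralizer. We can then choose nonzero elements $x_1,x_2,\dots$ of strictly increasing degrees, each commuting with $\fe$ and with its predecessors. We can also arrange that $[x_i,x_i]=0$, by replacing $x_i$ with $[x_i,x_i]$ when that is nonzero. The $x_i$ span an abelian subalgebra $\fa$, which is an ideal of $\fe+\fa$.

By the Poincar\'e--Birkhoff--Witt theorem, the $\fa$-module $M$ is a sum of shifted copies of the dual of $U\fa$. The Koszul complex of that dual is the colimit of the tensor products $J_1\otimes\cdots\otimes J_i$, where $J_i$ is the corresponding complex for $\bQ x_i$. The maps of the colimit system tensor with the element of $J_{i+1}$ dual to $1$. That element is a boundary, since up to sign it is $x_{i+1}$ times the element dual to $x_{i+1}$. Thus $H_*(\fa;M)=0$. The Hochschild--Serre spectral sequence gives $H_*(\fe+\fa;M)=0$, contrary to the choice of $\fe$.
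\end{proof}

\begin{prop}\label{generators}
If $Y$ is hyperbolic and $k$ is large, then $Ck$-Lipschitz maps carry at least $e^{ck}$ homogeneous classes of positive degree in $H_*(\Omega^n_0Y)$ that are linearly independent modulo decomposables.
\end{prop}

\begin{proof}
For a loop $\alpha$ and $g\in\Omega^nY$, let $\alpha\cdot g\in\Omega^nY$ be the map that is a rescaled copy of $g$ on the concentric cube of side $1/2$ and that runs radially along $\alpha$ in the surrounding collar. Its Lipschitz constant is at most a fixed multiple of the larger of those of $\alpha$ and $g$.

Since $|z_i|\geq n$, the element $z_i$ corresponds to a spherical class $\zeta_i$ of positive degree in $H_*(\Omega^n_0Y)$. These finitely many classes are carried by $C$-Lipschitz maps. By Theorem \ref{gromov}(i), the class $x\cdot\zeta_i$ is carried by $Ck$-Lipschitz maps for every $x\in\fg_{\leq k}$.

Let $\sigma\colon H_*(\Omega^n_0Y)\to H_{*+n-1}(\Omega Y)$ be the iterated homology suspension, which annihilates decomposables. The map
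\[ \Omega Y\times\Omega^nY\times S^{n-1}\to\Omega Y,\qquad(\alpha,g,s)\mapsto(\alpha\cdot g)(s,-), \]
is homotopic to conjugation, $\alpha\,g(s,-)\,\alpha^{-1}$. Indeed, it is conjugation when $s$ lies over the inner cube. For other $s$ it runs along an initial segment of $\alpha$ and back, and we lengthen that segment to all of $\alpha$. Since $x$ is primitive, it follows that $\sigma(x\cdot\zeta_i)=\pm[x,z_i]$. Now apply Lemma \ref{brackets}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The division of $I^n$ into $q^n$ equal cubes is a point of the little $n$-cubes operad. Its action multiplies Lipschitz constants by at most $q$ and induces the Pontryagin product. Thus a product of at most $q^n$ classes that are carried by $L_0$-Lipschitz maps is carried by $qL_0$-Lipschitz maps. Recall also that $H_*(\Omega^n_0Y)$ is the free graded commutative algebra on $\pi_{*}(\Omega^n_0Y)\otimes\bQ$.

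Let $Y$ be hyperbolic, and let $c$ and $C$ be the constants of Proposition \ref{generators}. For large $L$, set
\[ k=\big\lceil(n+1)c^{-1}\log L\big\rceil,\qquad q=\lfloor L/(Ck)\rfloor,\qquad m=q^n\leq L^n. \]
The proposition gives $A\geq L^{n+1}$ classes, and these form part of a set of free generators. The products of their $m$-element subsets are linearly independent and are carried by $L$-Lipschitz maps. Hence
\[ \beta_n(Y;L)\geq\binom Am\geq\Big(\frac Am\Big)^m\geq L^m. \]
Since $m\log L\asymp L^n/(\log L)^{n-1}$, this is the lower bound in (i). The upper bound is Theorem \ref{upper}.

If $Y$ is elliptic, then $H_*(\Omega^n_0Y)$ is the tensor product of a polynomial algebra on $r$ generators and a finite dimensional exterior algebra. All monomials with at most $cL^n$ factors are carried by $L$-Lipschitz maps. No nonzero class of degree greater than $\dim B\leq CL^n$ is so carried. Both counts have order $L^{nr}$, which proves (ii).
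\end{proof}

\section{Remarks on sharpness and on other settings}\label{remarks}

\subsection{A remark on the vanishing theorem}
For hyperbolic $Y$, the bound in Theorem \ref{vanish} is sharp up to its constant. By \eqref{exp}, at least half of the classes of Proposition \ref{generators} have degree at least $c'k$, for some $c'>0$. Choose $m$ of these, say $\xi_1,\dots,\xi_m$, and choose primitive cohomology classes $u_i$ with $\langle u_i,\xi_j\rangle=\delta_{ij}$. Then
\[ \langle u_1\cdots u_m,\ \xi_1\cdots\xi_m\rangle=\pm1. \]
The homology class here is carried by $L$-Lipschitz maps with $L=Ck\lceil m^{1/n}\rceil$. Its degree is at least $c'km$, which is comparable to $L\,m^{1-1/n}$.

\subsection{A remark on other domains}
Theorem \ref{main} shows that Theorem \ref{upper} cannot be improved as a general statement. We have not determined the order of growth for every individual domain. For a torus, for example, cup products in the domain cause Whitehead products supported in a disc to vanish in the function space, so the classes of Section \ref{lower} do not give a lower bound.

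\subsection{A remark on finite fields}
Our results are in characteristic zero. There the cohomology of $\Omega^n_0Y$ is generated by classes that are detected on single loops in the domain. Over $\mathbb{F}_p$, the lower Dyer--Lashof operations \cite{CLM} produce generators that suspend to zero in $H_*(\Omega Y)$. We do not know whether Theorem \ref{upper} holds with those coefficients.

\begin{thebibliography}{BMW}

\bibitem[Alp]{Alp} H. Alpert, \emph{Restricting cohomology classes to disk and segment configuration spaces}, arXiv:1608.06612.

\bibitem[BGM]{BGM} A. Berdnikov, L. Guth, and F. Manin, \emph{Degrees of maps and multiscale geometry}, arXiv:2207.12347.

\bibitem[BMW]{BMW} J. Block, F. Manin, and S. Weinberger, \emph{Persistent homology of function spaces}, arXiv:2505.16907.

\bibitem[Che]{Chen} K.-T. Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. \textbf{83} (1977), 831--879.

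\bibitem[CLM]{CLM} F. R. Cohen, T. J. Lada, and J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem[FHT1]{FHT} Y. F\'elix, S. Halperin, and J.-C. Thomas, \emph{Rational homotopy theory}, Grad. Texts in Math. 205, Springer, 2001.

\bibitem[FHT2]{FHT2} Y. F\'elix, S. Halperin, and J.-C. Thomas, \emph{Growth and Lie brackets in the homotopy Lie algebra}, Homology Homotopy Appl. \textbf{4} (2002), no. 2, 219--225.

\bibitem[GTZ]{GTZ} G. Ginot, T. Tradler, and M. Zeinalian, \emph{A Chen model for mapping spaces and the surface product}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010), 811--881.

\bibitem[Gr1]{Gr1} M. Gromov, \emph{Homotopical effects of dilatation}, J. Differential Geom. \textbf{13} (1978), 303--310.

\bibitem[Gr2]{Gr2} M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Progr. Math. 152, Birkh\"auser, 1999.

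\bibitem[Gut]{Guth} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. \textbf{18} (2009), 1917--1987.

\bibitem[Man]{Man} F. Manin, \emph{Plato's cave and differential forms}, arXiv:1801.00335.

\bibitem[May]{May} J. P. May, \emph{The geometry of iterated loop spaces}, Lecture Notes in Math. 271, Springer, 1972.

\bibitem[MZZ]{MZZ} J. P. May, R. Zhang, and F. Zou, \emph{Unital operads, monoids, monads, and bar constructions}, arXiv preprint, 2020.

\bibitem[VS]{VS} M. Vigu\'e-Poirrier and D. Sullivan, \emph{The homology theory of the closed geodesic problem}, J. Differential Geom. \textbf{11} (1976), 633--644.

\end{thebibliography}

\end{document}
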